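\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dc}{\mathrm{d}^c}
\newcommand{\ddc}{\mathrm{dd}^c}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\begin{center}\LARGE
The Sample Range of High-Dimensional Data:\\
An Isomorphic Form of the Simplex Conjecture
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The simplex conjecture asserts that, among $d$-dimensional convex bodies of volume one, the convex hull of $n$ uniform random points leaves the least expected volume uncovered in the simplex. We prove this up to a factor $c^d$, with one absolute constant $c$ for all bodies, dimensions and sample sizes. In particular, the conjectured inequality is true if the simplex is given $B^d n$ points instead of $n$, with $B$ absolute.

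The main step is a version of the B\'ar\'any--Larman inequality for the wet part with the optimal order in the dimension. We also obtain the corresponding bound for the expected number of facets. Both rest on a lower bound for the volume of balls in Funk geometry, which is proved by complex analysis.
\end{abstract}

\section{Introduction}

Let $K\subset\R^d$, $d\ge2$, be a convex body of volume $|K|=1$, and let $X_1,\dots,X_n$ be independent uniform points in $K$. Their sample range is the random polytope $K_n=\conv[X_1,\dots,X_n]$. The way in which $\E|K_n|$ depends on the body is delicate. Without the normalization, it is not even monotone under inclusion. This was shown by Rademacher \cite{rad} for $d\ge4$, and by Kunis, Reichenwallner and Reitzner \cite{krr} for $d=3$, whose counterexample is a perturbed tetrahedron.

Behind such comparisons stands a much older question, which goes back to Sylvester: {\it Which body is filled fastest by its sample range?} The slowest is the ellipsoid, by a theorem of Groemer \cite{groemer}. The {\it simplex conjecture} says that the fastest is the simplex $T$ of volume one:
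\begin{equation}\label{eq:conj}
\E|K_n|\le\E|T_n|,\qquad\text{that is,}\qquad \E|K\setminus K_n|\ge\E|T\setminus T_n| .
\end{equation}
This is known in the plane \cite{dl}, and in the limit $n\to\infty$ for a fixed body \cite{bb}. It is open already for four points in $\R^3$. The analogous statement for the second moment of a random simplex is the subject of the recent preprint \cite{oai-slicing}.

In high dimensions, one first asks for such an inequality up to a factor $C^d$. The two forms of \eqref{eq:conj} then become different problems. The first form is the relevant one for small samples. For $n=d+1$ it is equivalent to the slicing conjecture, and thus to Meckes' weak monotonicity conjecture (see \cite{rad}), and it was settled by Klartag and Lehec \cite{kl}. The second form is the relevant one when the sample range fills most of the body. Our main result settles this form.

\begin{theorem}\label{Th1}
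There are an absolute constant $c>0$ and an absolute integer $B$ with the following property. If $d\ge2$, $n\ge d+1$, and $K\subset\R^d$ is a convex body of volume one, then
\[
\E|K\setminus K_n|\ \ge\ c^d\,\E|T\setminus T_n|
\qquad\text{and}\qquad
\E|K_n|\ \le\ \E|T_{B^dn}| .
\]
\end{theorem}

Write $f_k$ for the number of $k$-faces. By Efron's identity $\E f_0(K_{n+1})=(n+1)\E|K\setminus K_n|$, the simplex also minimizes the expected number of extreme points of the sample up to the factor $c^d$. We stress that we do not prove the exact inequality \eqref{eq:conj}. The substance of Theorem~\ref{Th1} lies in samples of superexponential size, since for $n\le e^{O(d)}$ it follows from $\E f_0\ge1$.

For $x\in K$, let $v(x)$ be the least volume of $K\cap H$ over all closed halfspaces $H$ containing $x$. The {\it wet part} of $K$ is $K(t)=\{x\in K: v(x)\le t\}$. B\'ar\'any and Larman \cite{bl} proved that $|K(t)|\ge c(d)\,t\log^{d-1}(1/t)$ for small $t$, which gives \eqref{eq:conj} up to a constant depending on $d$. This is the closest earlier result. Its proof loses factors of the order $d^d$, and removing them is the main task here.

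\begin{theorem}\label{Th2}
For every convex body $K\subset\R^d$ of volume one, $d\ge2$, and every $0<t<1$,
\[
|K(t)|\ \ge\ \frac{t}{9d}\left(\frac{\log(1/t)}{2\pi d}\right)^{d-1}.
\]
\end{theorem}

The order in $d$ is best possible: Sch\"utt's formula \cite{schuett} gives $|T(t)|\sim(d+1)\,t\,(\log(1/t)/d)^{d-1}$ as $t\to0$. Our method also applies to the other end of the $f$-vector.

\begin{theorem}\label{Th3}
There is an absolute constant $c>0$ such that, for every convex body $K\subset\R^d$, $d\ge2$, and every $n\ge e^{3d}$,
\[
\E f_{d-1}(K_n)\ \ge\ \left(\frac{c\log n}{\sqrt d}\right)^{d-1}.
\]
\end{theorem}

Here, too, only the value of $c$ can be improved. Lower bounds for facet numbers of exponentially large samples from product and log-concave measures were recently studied by Brazitikos and Pafis \cite{bp}.

\bigskip
All three theorems come from one inequality. Let $K^\circ$ denote the polar body, and for $x$ in the interior of $K$ put
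\[
\chi(x)=|(K-x)^\circ| .
\]

\begin{prop}\label{prop:main}
If $K\subset\R^d$, $d\ge2$, is a convex body with the origin in its interior, then for all $R>0$,
\[
\int_{(1-e^{-R})K}\chi(x)\,dx\ \ge\ \frac{R^d}{d!}.
\]
\end{prop}

Up to normalization, the left side is the Holmes--Thompson volume of a ball of radius $R$ in the Funk geometry of $K$. Faifman, Vernicos and Walsh \cite{fvw} conjectured that it is minimized by a centered simplex, for which it is asymptotic to $(d+1)R^d/d!$. So for large $R$ the proposition is sharp up to the factor $d+1$. As $R\to0$ it gives $|K||K^\circ|\ge1/d!$, a form of the Bourgain--Milman inequality \cite{bm}. A bound of order $R^d$ for Hilbert balls, with a constant depending on $d$, is due to Vernicos \cite{vernicos}.

The scheme of the proof of Proposition~\ref{prop:main}, a holomorphic mass estimate followed by a packing of normal cones, is adapted from OpenAI's work on the symmetric Mahler conjecture \cite{oai-mahler}, which is credited here from memory. We apply it to arbitrary bodies, using a planar domain whose harmonic measure is spread evenly over many scales. The domain is an instance of Gross' conformal Skorokhod embedding \cite{gross}. No result of these two papers is assumed. The passage from a whole Funk ball to a single scale uses two monotonicity arguments. They are close in spirit to those developed for the monotonicity of $\E f_0(K_n)$ in $n$ by Devillers et al.\ \cite{dggmr}, Aiger \cite{aiger}, and Pafis and Tziotziou \cite{pt}.

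\bigskip
Section~\ref{sec:polar} contains the proof of Proposition~\ref{prop:main}. In Section~\ref{sec:wet} we estimate the wet part and compare the result with the simplex. Facets are treated in Section~\ref{sec:facets}. Standard facts from convex and integral geometry can be found in \cite{schneider} and \cite{sw}. Throughout, $\kappa_d$ is the volume of the unit ball, and $c_i$, $C_i$ are positive absolute constants.

\section{Integrated Volumes of Polar Bodies}\label{sec:polar}

Fix $R>0$, and put
\[
\alpha=\frac{R}{e^R-1},\qquad \beta=\alpha e^R .
\]
Then $e^{-R}\le\alpha<1<\beta$. We begin with the planar domain.

\begin{lemma}\label{lem:domain}
There are a continuous function $H$ on $[\alpha,\beta]$, positive in the interior and zero at the endpoints, and a conformal map $\Phi$ of the unit disc onto
\[
D=\{\xi+i\eta:\ \alpha<\xi<\beta,\ |\eta|<H(\xi)\},
\]
continuous on the closed disc, with $\Phi(0)=1$ and the following properties. If $\Theta$ is uniform on $[-\pi,\pi]$ and $\zeta=\Phi(e^{i\Theta})$, then
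\begin{enumerate}
\item[(a)] $\operatorname{Re}\zeta$ has density $1/(R\xi)$ on $[\alpha,\beta]$, and the sign of $\operatorname{Im}\zeta$ is an independent fair sign;
\item[(b)] $\zeta$ lies on any given line with probability zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $p(\theta)=\beta e^{-R|\theta|/\pi}$ on $[-\pi,\pi]$ is even and has mean one. It is continuous on the circle and piecewise smooth, so $p(\theta)=1+\sum_{k\ge1}p_k\cos k\theta$ with $p_k=O(k^{-2})$. Hence $\Phi(w)=1+\sum_{k\ge1}p_kw^k$ is continuous on the closed disc, holomorphic inside, and $\operatorname{Re}\Phi(e^{i\theta})=p(\theta)$. Its imaginary part is odd in $\theta$. For $0<\theta<\pi$, the formula for the conjugate of an even function gives
\[
\operatorname{Im}\Phi(e^{i\theta})=\frac{\sin\theta}{\pi}\int_0^\pi\frac{p(s)-p(\theta)}{\cos s-\cos\theta}\,ds>0,
\]
because both $p$ and $\cos$ are strictly decreasing on $[0,\pi]$.

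Thus $\Phi$ maps the unit circle injectively onto the union of the graphs of $H$ and $-H$, for a function $H$ as in the statement. By the argument principle, $\Phi$ maps the disc conformally onto the domain $D$ bounded by this curve. Property (a) holds because $\log p(\Theta)$ is uniform on $[\log\alpha,\log\beta]$.

Since $p$ is real analytic on $(0,\pi)$, the map $\Phi$ extends analytically across both open semicircles. Each of them is mapped to an arc joining $\beta$ to $\alpha$ through nonreal points, so neither arc lies in a line. By analyticity, a given line is met for at most countably many $\theta$. This is (b).
\end{proof}

Now let $a_1,\dots,a_m\in\R^d$, $m\ge d$, be vectors any $d$ of which are linearly independent. Put $\ell_j(z)=1+\langle a_j,z\rangle$, extended complex linearly to $z\in\CC^d$. Let $\zeta_1,\dots,\zeta_m$ be independent copies of $\zeta$. For each $d$-element set $I\subset\{1,\dots,m\}$, define the random point $z_I\in\CC^d$ by
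\[
\ell_j(z_I)=\zeta_j,\qquad j\in I .
\]
Call $I$ {\it feasible} if $\ell_j(z_I)\in\overline D$ for all $j=1,\dots,m$.

\begin{lemma}\label{lem:mass}
We have $\sum_I\P(I\text{ is feasible})\ge1$.
\end{lemma}

\begin{proof}
Let $\varphi=\Phi^{-1}$ and $\Omega=\{z\in\CC^d:\ell_j(z)\in D\text{ for all }j\}$. For a positive integer $N$, define on $\Omega$
\[
F_j=(\varphi\circ\ell_j)^N,\qquad U=\sum_{j=1}^m|F_j|^2 .
\]
Since the $a_j$ span $\R^d$, the function $U$ vanishes only at the origin, and $\{U\le r\}$ is a compact subset of $\Omega$ for $r<1$. Let $J_I$ be the complex Jacobian of $(F_j)_{j\in I}$, and $\lambda$ Lebesgue measure on $\CC^d$. We first prove the following case of Lelong's inequality:
\begin{equation}\label{eq:lelong}
\int_{\{U<1\}}\sum_I|J_I|^2\,d\lambda\ \ge\ \frac{(N\pi)^d}{d!}.
\end{equation}

Write $\dc=\frac{i}{4\pi}(\bar\partial-\partial)$ and $\omega[\psi]=\dc\psi\wedge(\ddc\psi)^{d-1}$. By the Cauchy--Binet formula,
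\[
(\ddc U)^d=\frac{d!}{\pi^d}\sum_I|J_I|^2\,d\lambda .
\]
Let $r\in(0,1)$ be a regular value of $U$. For small $\varepsilon>0$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int_{\{U<r\}}(\ddc U)^d=\int_{\{U=r\}}\omega[U]
=r^d\int_{\{U=r\}}\omega[\log U]\ \ge\ r^d\int_{\{|z|=\varepsilon\}}\omega[\log U].
\end{equation}
The second equality holds because $\mathrm{d}U$ vanishes along the level set. The inequality holds because $\log U$ is smooth and plurisubharmonic away from the origin.

As $\varepsilon\to0$, the functions $\varepsilon^{-2N}U(\varepsilon z)$ converge smoothly near the unit sphere $S$ to
\[
U_0(z)=|\varphi'(1)|^{2N}\sum_j|\langle a_j,z\rangle|^{2N},
\]
which is positive there. So the last integral in \eqref{eq:stokes} tends to $\int_S\omega[\log U_0]$. To evaluate it, note that $g=\log U_0-N\log|z|^2$ is a smooth function on the projective space $\CC P^{d-1}$. For $\psi_s=N\log|z|^2+sg$, an integration by parts on $S$ yields
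\[
\frac{\partial}{\partial s}\int_S\omega[\psi_s]=d\cdot\int_S\dc g\wedge(\ddc\psi_s)^{d-1}=0 .
\]
Indeed, the integrand is the pullback of a $(2d-1)$-form on $\CC P^{d-1}$, a manifold of real dimension $2d-2$. Therefore
\[
\int_S\omega[\log U_0]=N^d\int_S\omega[\log|z|^2]=N^d\int_{\{|z|<1\}}(\ddc|z|^2)^d=N^d .
\]
Letting $r\to1$ through regular values proves \eqref{eq:lelong}.

Next we bound each term in \eqref{eq:lelong}. Fix $I$. For $w=(w_j)_{j\in I}$ in the closed polydisc, let $z(w)$ solve $\ell_j(z)=\Phi(w_j)$, $j\in I$. Let $W_I$ be the closed set of those $w$ for which $\ell_j(z(w))\in\overline D$ for all $j$. On $\{U<1\}$ we make the injective substitution
\[
\varphi(\ell_j(z))=w_j=\rho_j^{1/(2N)}e^{i\theta_j},\qquad j\in I .
\]
Then $w\in W_I$, and $\rho$ lies in the simplex $\Sigma=\{\rho\ge0,\ \sum_{j\in I}\rho_j\le1\}$ of volume $1/d!$. Moreover,
\[
|J_I|^2\,d\lambda(z)=\prod_{j\in I}N^2|w_j|^{2N-2}\,d\lambda(w)=(N\pi)^d\,d\rho\,\frac{d\theta}{(2\pi)^d}.
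\]
Thus \eqref{eq:lelong} implies
\[
1\le\sum_I d!\int_\Sigma\int_{[-\pi,\pi]^d}\mathbf 1_{W_I}\Big(\big(\rho_j^{1/(2N)}e^{i\theta_j}\big)_{j\in I}\Big)\frac{d\theta}{(2\pi)^d}\,d\rho .
\]
Let $N\to\infty$. Since $W_I$ is closed, the upper limit of the integrand is almost everywhere at most $\mathbf 1_{W_I}((e^{i\theta_j})_{j\in I})$. The reverse Fatou lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The integral in the proposition is continuous in $K$. We may therefore assume that
\[
K=\{x\in\R^d:\ell_j(x)\ge0,\ j=1,\dots,m\},
\]
where $(a_1,\dots,a_m)$ avoids any prescribed null set. In particular, any $d$ of the $a_j$ are independent.

We may also assume that almost surely
\begin{equation}\label{eq:generic}
\ell_j(z_I)\notin\bd D\qquad\text{for all $I$ and all $j\notin I$}.
\end{equation}
To see this, fix the vectors $a_k$, $k\in I$. By Lemma~\ref{lem:domain}(b) and $d\ge2$, the numbers $\langle a_k,z_I\rangle=\zeta_k-1$, $k\in I$, almost surely span $\CC$ over $\R$. Then $a\mapsto\langle a,z_I\rangle$ maps $\R^d$ onto $\CC$. As $\bd D$ has area zero, only a null set of vectors $a_j$ violates \eqref{eq:generic}, and Fubini's theorem applies.

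For $x\in\R^d$ with $\alpha<\ell_j(x)<\beta$ for all $j$, consider the polytope
\[
Q_x=\{y\in\R^d:\ |\langle a_j,y\rangle|\le H(\ell_j(x)),\ j=1,\dots,m\}.
\]
For $\sigma\in\{-1,1\}^I$, let $E_{I,\sigma}$ be the set of those $x$ for which the solution $y$ of
\[
\langle a_j,y\rangle=\sigma_jH(\ell_j(x)),\qquad j\in I,
\]
satisfies the inequalities with $j\notin I$ strictly. Since $\ell_j(x)>\alpha$ for all $j$, we have
\[
E_{I,\sigma}\subset(1-\alpha)K\subset(1-e^{-R})K .
\]
Write $z_I=x+iy$, and let $\sigma_j$ be the sign of $\operatorname{Im}\zeta_j$. By \eqref{eq:generic}, almost surely $I$ is feasible if and only if $x\in E_{I,\sigma}$. Hence Lemma~\ref{lem:mass} and Lemma~\ref{lem:domain}(a) give
\begin{equation}\label{eq:sum}
1\le\frac1{(2R)^d}\sum_{I,\sigma}\int_{E_{I,\sigma}}\frac{|\det(a_j)_{j\in I}|}{\prod_{j\in I}\ell_j(x)}\,dx
=\frac{d!}{(2R)^d}\sum_{I,\sigma}\int_{E_{I,\sigma}}|S_{I,\sigma}(x)|\,dx ,
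\end{equation}
where $S_{I,\sigma}(x)$ is the simplex with vertices $0$ and $\sigma_ja_j/\ell_j(x)$, $j\in I$.

Fix $x$. If $x\in E_{I,\sigma}$, then the corresponding point $y$ is a vertex of $Q_x$, and its normal cone is generated by the vectors $\sigma_ja_j$, $j\in I$. The inequalities which are tight at $y$ determine $(I,\sigma)$, so different pairs give different vertices. Normal cones of different vertices have disjoint interiors, and hence so do the simplices $S_{I,\sigma}(x)$.

All these simplices lie in $\conv(P\cup-P)$, where
\[
P=\conv\{-a_j/\ell_j(x):j=1,\dots,m\}=(K-x)^\circ .
\]
Rogers and Shephard \cite{rs} proved that $|\conv(P\cup-P)|\le2^d|P|$ for every convex body $P$ containing the origin. Therefore
\[
\sum_{(I,\sigma):\,x\in E_{I,\sigma}}|S_{I,\sigma}(x)|\le2^d\chi(x).
\]
Inserting this into \eqref{eq:sum} proves the proposition.
\end{proof}

\section{Proof of Theorems 1 and 2}\label{sec:wet}

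We need two properties of $\chi$. The first says that points with large $\chi$ are wet. It is a form of the comparison of floating bodies and Santal\'o regions by Meyer and Werner \cite{mw}. We use the Blaschke--Santal\'o inequality: every convex body $P$ has an interior point $s$, its Santal\'o point, with $|P|\,|(P-s)^\circ|\le\kappa_d^2$.

\begin{lemma}\label{lem:santalo}
For every interior point $x$ of $K$, we have $v(x)\chi(x)\le\kappa_d^2$.
\end{lemma}

\begin{proof}
Let $s$ be the Santal\'o point of $P=(K-x)^\circ$. The map $y\mapsto y/(1-\langle s,y\rangle)$ takes $K-x$ onto $(P-s)^\circ$. Hence
\[
\frac{\kappa_d^2}{\chi(x)}\ge|(P-s)^\circ|=\int_{K-x}\frac{dy}{(1-\langle s,y\rangle)^{d+1}}\ge\big|\{y\in K-x:\langle s,y\rangle\ge0\}\big|\ge v(x).\qedhere
\]
\end{proof}

The second property controls the growth of $\chi$ along rays.

\begin{lemma}\label{lem:ray}
If the origin is interior to $K$ and $z\in\bd K$, then $\tau(1-\tau)^d\chi((1-\tau)z)$ is a nonincreasing function of $\tau\in(0,1)$.
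\end{lemma}

\begin{proof}
Let $h_K$ be the support function of $K$, and $\mathcal C=\{(s,y)\in\R\times\R^d:s\ge h_K(y)\}$. Put $\gamma=\tau/(1-\tau)$ and
\[
Z(\gamma)=\int_{\mathcal C}e^{-(s-\langle z,y\rangle)-\gamma s}\,ds\,dy .
\]
We integrate in $s$, rescale $y$ by $1-\tau$, and use $d!\,\chi(x)=\int_{\R^d}e^{-h_K(y)+\langle x,y\rangle}dy$. This gives
\[
\gamma Z(\gamma)=d!\,\tau(1-\tau)^d\chi((1-\tau)z).
\]
Choose an outer normal $y_0$ of $K$ at $z$ with $h_K(y_0)=\langle z,y_0\rangle=1$, and substitute $y=y'+sy_0$. Since $(1,y_0)\in\mathcal C$ and $h_K\ge0$, the set of $s$ with $(s,y'+sy_0)\in\mathcal C$ is either empty or a halfline $[s_0(y'),\infty)$ with $s_0(y')\ge0$. Thus
\[
\gamma Z(\gamma)=\int e^{\langle z,y'\rangle-\gamma s_0(y')}\,dy',
\]
the integral being taken over those $y'$ for which the set is not empty. This is nonincreasing in $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
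Put
\[
R=\frac{\log(1/t)}{d},\qquad a=e^{-R},\qquad \varrho=\frac R{2\pi},
\]
so that $t=a^d$. A cap of volume $t$ is contained in $K(t)$, and therefore
\begin{equation}\label{eq:trivial}
|K(t)|\ge t .
\end{equation}
This proves the theorem if $\varrho^d<4$. Assume from now on that $\varrho^d\ge4$. In particular, $a<1/2$.

Place the origin at the Santal\'o point of $K$, and set $\psi=\chi/\kappa_d^2$. Then $\psi(0)\le1$. For $x\in(1-\tau)K$ we have $K-x\supset\tau K$, and hence
\begin{equation}\label{eq:psi}
\psi(x)\le\tau^{-d}.
\end{equation}
For $z\in\bd K$, put $G_z(\tau)=\tau(1-\tau)^d\psi((1-\tau)z)$. Let $\nu$ be the cone measure on $\bd K$. It is a probability measure, and in the coordinates $x=(1-\tau)z$ the volume element is $d\cdot(1-\tau)^{d-1}\,d\tau\,\nu(dz)$.

We have $d!\,\kappa_d^2=\pi^dd!/\Gamma(1+d/2)^2\le(2\pi)^d$. So Proposition~\ref{prop:main} gives $\int_{(1-a)K}\psi\ge\varrho^d$. By \eqref{eq:psi}, the set $\frac12K$ contributes at most one to this integral. Lemma~\ref{lem:ray} now yields
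\[
\varrho^d-1\le d\int_{\bd K}\int_a^{1/2}\frac{G_z(\tau)}{\tau(1-\tau)}\,d\tau\,\nu(dz)
\le d\,\log\frac{1-a}{a}\int_{\bd K}G_z(a)\,\nu(dz).
\]
The logarithm is at most $R=2\pi\varrho$, and so
\begin{equation}\label{eq:G}
\int_{\bd K}G_z(a)\,\nu(dz)\ \ge\ \frac34\cdot\frac{\varrho^{d-1}}{2\pi d}\ \ge\ \frac{\varrho^{d-1}}{9d}.
\end{equation}

By \eqref{eq:psi} we have $tG_z(a)\le a$. If $0<\tau\le tG_z(a)$, then Lemmas~\ref{lem:santalo} and~\ref{lem:ray} give
\[
v((1-\tau)z)\le\frac{\tau(1-\tau)^d}{G_z(\tau)}\le\frac{\tau}{G_z(a)}\le t .
\]
All these points are wet. Consequently,
\[
|K(t)|\ge\int_{\bd K}\Big(1-\big(1-tG_z(a)\big)^d\Big)\,\nu(dz)\ge t\int_{\bd K}G_z(a)\,\nu(dz),
\]
and \eqref{eq:G} completes the proof.
\end{proof}

For Theorem~\ref{Th1} we need a matching upper bound for the simplex which is uniform in $d$. Put
\[
b(n)=\frac1n\max\Big\{1,\frac{\log n}{d}\Big\}^{d-1}.
\]

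\begin{lemma}\label{lem:simplex}
For all $n\ge d+1$, we have $\E|T\setminus T_n|\le C_1^d\,b(n)$.
\end{lemma}

\begin{proof}
As in \cite{bl}, we use the set $T\cap(2x-T)$, which is symmetric about $x$. Let $u(x)$ be its volume. Suppose that it contains exactly $j\ge1$ sample points. By Wendel's theorem \cite{wendel}, their convex hull misses $x$ with probability
\[
2^{1-j}\sum_{k=0}^{d-1}\binom{j-1}{k}\le2^{1-j}\,2^{d-1}\Big(\frac32\Big)^{j-1}\le2^d\Big(\frac34\Big)^j .
\]
The last bound is also valid for $j=0$. Averaging over $j$ gives
\[
\P(x\notin T_n)\le2^de^{-nu(x)/4}.
\]

Let $x_0,\dots,x_d$ be the barycentric coordinates of $x$. At the cost of a factor $d+1$, we consider only points for which $x_0$ is the largest one. In the coordinates $x_1,\dots,x_d$, volume is $d!$ times Lebesgue measure. Both points $x\pm z$ lie in $T$ if $|z_k|\le x_k$ for $k=1,\dots,d$ and $|z_1+\dots+z_d|\le x_0$. For $z$ uniform in the box $\prod_k[-x_k,x_k]$, the sum $z_1+\dots+z_d$ has an even unimodal density, and its modulus is at most $d\cdot x_0$. So the last condition holds with probability at least $1/d$. With $y_k=d\cdot x_k$ and $d!\ge(d/e)^d$, we obtain
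\[
u(x)\ge\frac{2^dd!}{d}\prod_{k=1}^dx_k\ge\frac1d\Big(\frac2e\Big)^d\prod_{k=1}^dy_k .
\]

For uniform $x$, the vector $y$ has density $d!/d^d\le1$ on $\{y\ge0,\ \sum y_k\le d\}$. This density is at most $e^de^{-\sum y_k}$. An exponential variable of mean one is stochastically larger than a uniform variable on $[0,1]$. A product of $d$ independent uniform variables has density $\log^{d-1}(1/s)/(d-1)!$. With $n'=n(2/e)^d/(4d)\le n$, it follows that
\[
\E|T\setminus T_n|\le(d+1)(2e)^d\int_0^1e^{-n's}\,\frac{\log^{d-1}(1/s)}{(d-1)!}\,ds .
\]
Substitute $r=n's$, and use $\log(1/s)\le\log n+\log_+(1/r)$. The integral is then at most
\[
\frac{2^{d-1}}{n'}\left(\frac{\log^{d-1}n}{(d-1)!}+1\right).
\]
Since $(d-1)!\ge(d/(2e))^{d-1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
A point of $K(1/n)$ lies in a cap of volume at most $1/n$. This cap contains no sample point with probability at least $(1-1/n)^n\ge1/4$. By Theorem~\ref{Th2} and \eqref{eq:trivial},
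\[
\E|K\setminus K_n|\ge\tfrac14|K(1/n)|\ge c_1^d\,b(n).
\]
Together with Lemma~\ref{lem:simplex}, this is the first assertion, with $c=c_1/C_1$.

For the second, choose an integer $B$ with $C_1(1+\log B)/B\le c_1$. Then
\[
\E|T\setminus T_{B^dn}|\le C_1^d\,b(B^dn)\le\Big(\frac{C_1(1+\log B)}{B}\Big)^db(n)\le\E|K\setminus K_n| .\qedhere
\]
\end{proof}

\section{Proof of Theorem 3}\label{sec:facets}

Let $|K|=1$, and now place the origin at the centroid of $K$. Fix $u\in S^{d-1}$, write $h=h_K(u)$, and put
\[
s(t)=\big|\{x\in K:h-\langle u,x\rangle\le t\}\big|,\qquad t\ge0 .
\]
Then $A(t)=s'(t)$ is the $(d-1)$-volume of the section at depth $t$. By the Brunn--Minkowski inequality, $s^{1/d}$ is concave. By Gr\"unbaum's inequality \cite{gruenbaum}, $s(h)\ge1/e$.

For a $(d-1)$-dimensional convex body $L$, let $M(L)$ be the expected volume of the simplex spanned by $d$ uniform points in $L$, divided by the volume of $L$. The affine Blaschke--Petkantschin formula gives
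\begin{equation}\label{eq:bp}
\E f_{d-1}(K_n)=\binom nd(d-1)!\int_{S^{d-1}}\int(1-s(t))^{n-d}A(t)^{d+1}M(L_{u,t})\,dt\,du .
\end{equation}
Here $L_{u,t}$ is the section at depth $t$, the inner integral runs over the nonempty sections, and $du$ is surface measure. By Groemer's theorem \cite{groemer}, $M$ is minimized by the ball. Kingman's formula for the ball \cite{kingman} and Stirling's formula then give
\begin{equation}\label{eq:M}
M(L)\ge\big(c_2/\sqrt d\,\big)^{d-1}.
\end{equation}

Define $R$ and $a=e^{-R}$ by $a^d=2ed/n$. Since $n\ge e^{3d}$ and $\log(2ed)\le3d/2$, we have
\begin{equation}\label{eq:R}
R\ge\frac{\log n}{2d}\ge\frac32 .
\end{equation}
Put $\delta=ah/(1-a)$, so that $\delta/(h+\delta)=a$. We insert $\chi(x)=\frac1d\int_{S^{d-1}}(h-\langle u,x\rangle)^{-d}du$ into Proposition~\ref{prop:main}, rescale $x$ by $1-a$, and integrate by parts. This gives
\begin{equation}\label{eq:dual}
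\frac{R^d}{d!}\le\frac1d\int_{S^{d-1}}\int_K\frac{dx\,du}{(h+\delta-\langle u,x\rangle)^d}
=\int_{S^{d-1}}\int_0^\infty\frac{s(t)}{(t+\delta)^{d+1}}\,dt\,du .
\end{equation}

Let $q(u)$ be the maximum of $s(t)/(t+\delta)^d$ over $t\ge0$, attained at $t^*$. The interval $[0,h]$ contributes at most $q(u)R$ to the last inner integral in \eqref{eq:dual}. For $t\ge h$ we have $s(t)\le e\,s(h)\le e\,q(u)(h+\delta)^d$, so the remaining part contributes at most $e\,q(u)/d\le2q(u)$. By \eqref{eq:R} and \eqref{eq:dual},
\begin{equation}\label{eq:q}
\int_{S^{d-1}}q(u)\,du\ \ge\ \frac{R^d}{d!\,(R+2)}\ \ge\ \frac{R^{d-1}}{3\,d!}.
\end{equation}

Moreover,
\[
s(t^*)\ge q(u)\delta^d\ge s(h)\,a^d\ge\frac{2d}n .
\]
If $0<s(t)<2d/n$, then $t<t^*$, and concavity gives
\[
(s^{1/d})'(t)\ge\frac{s(t^*)^{1/d}-s(t)^{1/d}}{t^*-t}\ge q(u)^{1/d}.
\]
In other words, $A(t)^d\ge d^dq(u)s(t)^{d-1}$ for these $t$. We restrict \eqref{eq:bp} to this range, use $s$ as the variable of integration, and apply \eqref{eq:M}:
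\[
\E f_{d-1}(K_n)\ge\Big(\frac{c_2}{\sqrt d}\Big)^{d-1}(d-1)!\,d^d\int_{S^{d-1}}q(u)\,du\ \binom nd\int_0^{2d/n}s^{d-1}(1-s)^{n-d}\,ds .
\]
The function $d\binom nd s^{d-1}(1-s)^{n-d}$ is a probability density on $[0,1]$ with mean $d/(n+1)$. By Markov's inequality, at least half of its mass lies in $[0,2d/n]$. With \eqref{eq:q} and \eqref{eq:R}, we arrive at
\[
\E f_{d-1}(K_n)\ \ge\ \frac1{6d}\Big(c_2\sqrt d\,R\Big)^{d-1}\ \ge\ \frac1{6d}\left(\frac{c_2\log n}{2\sqrt d}\right)^{d-1}.
\]
Since $6d\le12^{d-1}$, this proves Theorem~\ref{Th3}. \qed

\bigskip
The order of this bound is attained by the simplex. Affentranger and Wieacker \cite{aw} showed that, as $n\to\infty$,
\[
\E f_{d-1}(T_n)\sim(d+1)\,\frac{d^d}{d!}\,M(T')\log^{d-1}n ,
\]
where $T'$ is a $(d-1)$-simplex. The second moment of the normalized volume of a random simplex in $T'$ equals $(d-1)!/(d(d+1))^{d-1}$. Hence $M(T')\le d^{-(d-1)/2}$, and the right side is at most $(C_2\log n/\sqrt d\,)^{d-1}$.

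\begin{thebibliography}{99}

\bibitem{aw}
F.~Affentranger and J.~A.~Wieacker, On the convex hull of uniform random points in a simple $d$-polytope. {\it Discrete Comput. Geom.} {\bf 6} (1991), 291--305.

\bibitem{aiger}
D.~Aiger, Monotonicity of expected face numbers of random polytopes in $\R^3$. arXiv:2612.05819.

\bibitem{bb}
I.~B\'ar\'any and C.~Buchta, Random polytopes in a convex polytope, independence of shape, and concentration of vertices. {\it Math. Ann.} {\bf 297} (1993), 467--497.

\bibitem{bl}
I.~B\'ar\'any and D.~G.~Larman, Convex bodies, economic cap coverings, random polytopes. {\it Mathematika} {\bf 35} (1988), 274--291.

\bibitem{bm}
J.~Bourgain and V.~D.~Milman, New volume ratio properties for convex symmetric bodies in $\R^n$. {\it Invent. Math.} {\bf 88} (1987), 319--340.

\bibitem{bp}
S.~Brazitikos and M.~Pafis, Many facets in random polytopes from product and log-concave measures. arXiv:2608.26692.

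\bibitem{dl}
L.~Dalla and D.~G.~Larman, Volumes of a random polytope in a convex set. In: {\it Applied Geometry and Discrete Mathematics}, pp.~175--180, Amer. Math. Soc., Providence, 1991.

\bibitem{dggmr}
O.~Devillers, M.~Glisse, X.~Goaoc, G.~Moroz and M.~Reitzner, The monotonicity of $f$-vectors of random polytopes. {\it Electron. Commun. Probab.} {\bf 18} (2013), no.~23.

\bibitem{fvw}
D.~Faifman, C.~Vernicos and C.~Walsh, Volume growth of Funk geometry and the flags of polytopes. Preprint, 2023.

\bibitem{groemer}
H.~Groemer, On the mean value of the volume of a random polytope in a convex set. {\it Arch. Math.} {\bf 25} (1974), 86--90.

\bibitem{gross}
R.~Gross, A conformal Skorokhod embedding. {\it Electron. Commun. Probab.} {\bf 24} (2019), no.~68.

\bibitem{gruenbaum}
B.~Gr\"unbaum, Partitions of mass-distributions and of convex bodies by hyperplanes. {\it Pacific J. Math.} {\bf 10} (1960), 1257--1261.

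\bibitem{kingman}
J.~F.~C.~Kingman, Random secants of a convex body. {\it J. Appl. Probab.} {\bf 6} (1969), 660--672.

\bibitem{kl}
B.~Klartag and J.~Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound. {\it Geom. Funct. Anal.} {\bf 35} (2025).

\bibitem{krr}
S.~Kunis, B.~Reichenwallner and M.~Reitzner, Monotonicity of the sample range of 3-D data: Moments of volumes of random tetrahedra. arXiv:1612.01893.

\bibitem{mw}
M.~Meyer and E.~Werner, The Santal\'o-regions of a convex body. {\it Trans. Amer. Math. Soc.} {\bf 350} (1998), 4569--4591.

\bibitem{oai-mahler}
OpenAI, Preprint on the symmetric Mahler conjecture. \url{github.com/openai/math}, 2026.

\bibitem{oai-slicing}
OpenAI, A sharp entropy bound and the simplex inequality for isotropic constants. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{pt}
M.~Pafis and N.~Tziotziou, Monotonicity of the expected number of vertices of random polytopes in arbitrary dimension. arXiv:2612.45548.

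\bibitem{rad}
L.~Rademacher, On the monotonicity of the expected volume of a random simplex. {\it Mathematika} {\bf 58} (2012), 77--91.

\bibitem{rs}
C.~A.~Rogers and G.~C.~Shephard, Convex bodies associated with a given convex body. {\it J. London Math. Soc.} {\bf 33} (1958), 270--281.

\bibitem{schneider}
R.~Schneider, {\it Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge Univ. Press, Cambridge, 2014.

\bibitem{sw}
R.~Schneider and W.~Weil, {\it Stochastic and Integral Geometry}. Springer, Berlin, 2008.

\bibitem{schuett}
C.~Sch\"utt, The convex floating body and polyhedral approximation. {\it Israel J. Math.} {\bf 73} (1991), 65--77.

\bibitem{vernicos}
C.~Vernicos, Asymptotic volume in Hilbert geometries. {\it Indiana Univ. Math. J.} {\bf 62} (2013), 1431--1441.

\bibitem{wendel}
J.~G.~Wendel, A problem in geometric probability. {\it Math. Scand.} {\bf 11} (1962), 109--111.

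\end{thebibliography}

\end{document}
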